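\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}

\title[Recurrence of the random wind-tree model]{On the recurrence of the random Ehrenfest wind-tree model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the billiard in the plane among identical parallel rectangles whose centres form a Poisson process. We show that, at every density and in every direction, the billiard flow is almost surely recurrent. Moreover, the probability that the particle has not come back near its starting point by time $t$ is $O(1/\log t)$.
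\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the long-time behaviour of a billiard among randomly placed rectangles. Fix $a,b,\rho>0$, and let $\omega\subset\R^2$ be a Poisson process of intensity $\rho$, with law $\PP$. At each $z\in\omega$ we place the \emph{tree}
\[
K(z)=z+[-\tfrac a2,\tfrac a2]\times[-\tfrac b2,\tfrac b2].
\]
The trees are placed independently, so they may overlap. A point particle moves with constant speed in the \emph{table}
\begin{equation}\label{eq:table}
D(\omega)=\R^2\setminus\bigcup_{z\in\omega}K(z)
\end{equation}
and is reflected elastically at the boundary. If its initial velocity is $v=(v_1,v_2)$, then its velocity stays in $\V=\{(\pm v_1,\pm v_2)\}$. The flow on $D(\omega)\times\V$ is defined almost everywhere and preserves the Lebesgue measure. This is the \emph{random wind-tree model}, which goes back to P.~and T.~Ehrenfest \cite{EE}.

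We call the flow \emph{recurrent} if almost every point of any measurable set returns to that set at arbitrarily large times. When $\rho ab$ is small, the table has an unbounded component (see \cite{MR}), and the Poincar\'e recurrence theorem does not apply there. We ask whether the flow is nevertheless recurrent.

\subsection{Recurrence for planar cocycles}
The position of the particle is described by the Birkhoff sums $S_nf=\sum_{k=0}^{n-1}f\circ T^k$ of a function $f$ with values in $\Z^2$, over a probability preserving map $T$ (see Section \ref{sc:skew}). For integrable real-valued functions over an ergodic map, zero mean implies recurrence \cite{At}. This fails in the plane, where the usual tool is the following criterion.

\begin{theorem}[Conze \cite{Co}, Schmidt \cite{Sc}]\label{thm:CS}
Let $T$ be an ergodic automorphism of a probability space $(X,\mu)$, and let $f:X\to\R^2$ be measurable. If $S_nf/\sqrt n$ converges in distribution to a centred Gaussian law, then $\liminf_{n\to\infty}|S_nf|=0$ almost everywhere.
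\end{theorem}

No central limit theorem is known for the billiard in \eqref{eq:table}, and a non-degenerate one is not expected. Using kinetic expansions, Hauge and Cohen \cite{HC} found that the diffusion is abnormal when the trees may overlap. The reason is that two overlapping trees form a right-angled corner, which can send the particle back along its own path. Van Beijeren and Hauge \cite{vBH} predicted that at low density the mean square displacement grows like $t^{1-\gamma}$, with $\gamma>0$ proportional to the density. This is consistent with the simulations of Wood and Lado \cite{WL}. These arguments are not rigorous, and Theorem \ref{thm:CS} will play no role in our proof.

\subsection{Previous results on wind-tree models}
Most of what is known concerns the periodic model of Hardy and Weber \cite{HW}, which has one tree at each point of $\Z^2$. Recurrence in almost every direction was proved by Hubert, Leli\`evre and Troubetzkoy \cite{HLT} for a class of sizes $(a,b)$, and by Avila and Hubert \cite{AH} for all sizes. Fr\k{a}czek and Hubert \cite{FH} treated other periodic tables, and they observed that concave right-angled corners help to prove recurrence; see also Frenkel \cite{Fr}. These works rest on the fact that the unfolded table covers a compact translation surface. A random table has no such quotient.

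For non-periodic tables, Troubetzkoy \cite{Tr} proved that recurrence is generic in the sense of Baire. M\'alaga Sabogal and Troubetzkoy \cite{MT1,MT2} obtained generic ergodicity and unique ergodicity in almost every direction, by approximating with tables in which a closed ring of trees confines the particle. Category arguments of this kind give no information about the Poisson law. More generally, the recurrence of aperiodic billiards is described as largely open in \cite[Remark 4.5]{CL}.

The rigorous results on the Poisson model concern limits in which the trees become dilute. Gallavotti \cite{Ga} derived a linear Boltzmann equation in the Boltzmann--Grad limit. Lutsko and T\'oth \cite{LT} proved an invariance principle in dimension three, in a regime where the volume fraction of the trees tends to zero as the time tends to infinity.

\subsection{Recurrence at a fixed density}
We prove that the random wind-tree model is almost surely recurrent, for all $a$, $b$, $\rho$ and in every direction, and we give a rate (see Theorem \ref{thm:main}). This includes the case considered by the Ehrenfests, in which the trees are squares and the particle moves parallel to their diagonals. To our knowledge, recurrence was not known for any density at which the table has an unbounded component, in any direction other than the two trivial ones.

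Our starting point is an idea of Berk and Trujillo \cite{BT}, who proved the ergodicity of certain $\Z$-extensions of symmetric interval exchange transformations. They use an involution which conjugates the map to its inverse and changes the sign of the cocycle. Birkhoff sums along orbit segments centred at the fixed point of the involution then cancel. Since the map is a piecewise isometry, this control along one orbit spreads to a Rokhlin tower. In our setting, the involution is time reversal, the odd cocycle is the displacement, and the fixed points are the corners of Hauge and Cohen.

\section{Main result}\label{sc:main}

Let $\mathbf P$ be the law $\PP$ conditioned on $0\in D(\omega)$, and let $\mathbf E$ be the corresponding expectation. We denote by $q(t)$ the position of the particle which starts at the origin with velocity $v$.

\begin{theorem}\label{thm:main}
Let $a,b,\rho>0$, and let $v\in\R^2$ satisfy $v_1v_2\neq0$. Then, for $\PP$-almost every $\omega$, the billiard flow on $D(\omega)\times\V$ is recurrent. Moreover, there is $C=C(a,b,\rho,v)$ such that, for all $t\ge2$, $1\le s\le t$ and $0<r\le1$,
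\begin{equation}\label{eq:return}
\mathbf P\big(\text{there is no $u\in[s,t]$ with $|q(u)|<r$ and $\dot q(u)=v$}\big)\le\frac{Cs}{r^2\log t}
\end{equation}
and
\begin{equation}\label{eq:sausage}
\mathbf E\,\Leb\big\{x\in\R^2 : \dist\big(x,q([0,t])\big)\le1\big\}\le\frac{Ct}{\log t}.
\end{equation}
\end{theorem}

If $v_1v_2=0$, the particle simply bounces between two trees. In all other directions, the following fact shows that recurrence is not caused by trapping.

\begin{proposition}\label{prop:unbounded}
Let $v_1v_2\ne0$. For $\PP$-almost every $\omega$, no trajectory with velocities in $\V$ is periodic, and every such trajectory which lies in an unbounded component of $D(\omega)$ and is defined for all $t\ge0$ is unbounded.
\end{proposition}

Thus, if the origin lies in an unbounded component, then almost surely
\[
\liminf_{t\to\infty}|q(t)|=0\qquad\text{and}\qquad\limsup_{t\to\infty}|q(t)|=\infty.
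\]

The orders $1/\log t$ and $t/\log t$ are those of the simple random walk on $\Z^2$ \cite{DE}. We do not claim that they are sharp here, and we do not prove the power law predicted in \cite{vBH}. Let us also stress that overlaps are essential for our method, which says nothing about models whose trees are required to be disjoint.

\subsection{Proof strategy}
We record the cells of a square grid which the particle visits, and we estimate the probability $p_n$ that it does not return to its first cell within $n$ steps. A trajectory of $m$ steps is surrounded by a beam of parallel trajectories, whose width $w_m$ is typically at least of order $1/m$. If the beam ends at a concave corner, then it is folded onto itself and the particle returns (Lemma \ref{lem:cancel}).

In \cite{BT}, the fixed point is located inside a tower by means of Rauzy--Veech induction. We have no renormalization at our disposal, and we put the fixed point into the tower instead. At certain \emph{frontier times}, the particle faces a region which it has not explored. With conditional probability at least of order $w_m$, this region contains two trees which form a corner inside the beam (Proposition \ref{prop:reflector}). An isoperimetric inequality shows that a definite proportion of the visited cells are first entered at frontier times (Lemma \ref{lem:frontier}). Since the harmonic series diverges, the particle cannot keep finding new cells at a positive rate. In quantitative form, this becomes the inequality
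\[
p_{M^2}^2\log M\le C\Big(p_M+\frac1M\Big),
\]
from which the theorem follows.

\subsection{Outline of the article}
In Section \ref{sc:skew} we represent the billiard as a skew product. Section \ref{sc:towers} contains a counting lemma for orbit segments which avoid a small set. Frontier times are studied in Section \ref{sc:frontier}. In Section \ref{sc:reversal} we use time reversal to produce returns. We prove Theorem \ref{thm:main} in Section \ref{sc:proof} and Proposition \ref{prop:unbounded} in Section \ref{sc:trapping}.

\section{The billiard as a skew product}\label{sc:skew}

A diagonal linear map takes a Poisson process to a Poisson process, and it respects reflections in horizontal and vertical sides. Such a map, or a linear change of time, affects only the constant in Theorem \ref{thm:main}. From now on we therefore assume that
\[
\V=\{(\pm1,\pm1)\},\qquad a,b\le\tfrac1{10}.
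\]
The letters $c,C,C_1,C_2,\dots$ denote positive constants which depend only on $a$, $b$ and $\rho$. The values of $c$ and $C$ may change from line to line.

The \emph{cells} are the closed squares $Q_n=n+[0,1]^2$, $n\in\Z^2$, and we often identify $Q_n$ with $n$. Almost surely, each cell meets finitely many trees, no two sides of trees are collinear, and no side of a tree lies on a line of the grid. We only consider such $\omega$.

Let $\Sigma$ be the set of pairs $(x,v)$ such that $x$ lies on exactly one line of the grid and $v\in\V$. It is a disjoint union of open unit intervals, and we denote by $\lambda$ the length measure on it. Let $\kappa(x,v)\in\Z^2$ be the cell into which $v$ points at $x$. Eight of the intervals point into each cell. Put
\[
\Sigma_\omega=\{(x,v)\in\Sigma : x\in D(\omega)\},
\]
and let $F_\omega(x,v)$ be the state of the particle started at $(x,v)\in\Sigma_\omega$ when it next meets the grid.

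Suppose that a cell $Q$ meets $k$ trees. A \emph{node} of $Q$ is a point of $Q$ which lies both on a horizontal and on a vertical side, each belonging to $Q$ or to a tree. There are at most $4(k+1)^2$ nodes. From the eight intervals pointing into $Q$, remove the points which lie in trees, and the points whose trajectory reaches a node no later than its next arrival at $\partial Q$. Following trajectories backwards, we see that each node is the first node of at most four of them. Hence what remains is a union of at most $24(k+1)^2$ open intervals. We call them the \emph{exchanged intervals}.

\begin{lemma}\label{lem:isometry}
The map $F_\omega$ is defined on every exchanged interval, and it maps this interval isometrically onto a subinterval of $\Sigma_\omega$.
\end{lemma}

\begin{proof}
Let $J$ be an exchanged interval pointing into $Q$. The flow preserves the Lebesgue measure and $Q\times\V$ has finite measure, so almost every trajectory starting from $J$ leaves $Q$. Choose one of them. It meets a finite sequence of sides, the last of which is a side of $Q$. Let $J'\subset J$ be the set of points whose trajectories meet the same sequence. This set is open. It is also closed in $J$, because a limit of such trajectories either meets the same sequence of sides or runs into a node. Hence $J'=J$. Reflections preserve the width of a beam of parallel trajectories, and each velocity makes the angle $\pi/4$ with the lines of the grid. Thus $F_\omega|_J$ is an isometry.
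\end{proof}

Let $\I(x,v)=(x,-v)$. Since the billiard is reversible, we have
\begin{equation}\label{eq:reversal}
F_\omega\circ\I\circ F_\omega=\I,\qquad \kappa\circ\I\circ F_\omega=\kappa
\end{equation}
on the exchanged intervals. In particular, $F_\omega$ is invertible outside a countable set, and it preserves $\lambda$.

The map $(\omega,x,v)\mapsto(\omega,F_\omega(x,v))$ preserves the restriction of $\PP\times\lambda$ to $\{x\in D(\omega)\}$. It commutes with the measure preserving action of $\Z^2$ which translates $\omega$ and $x$ simultaneously. The set
\[
X=\{(\omega,x,v) : (x,v)\in\Sigma_\omega,\ \kappa(x,v)=0\}
\]
is a fundamental domain for this action, of measure $8e^{-\rho ab}$. We denote by $\mu$ the normalized restriction of $\PP\times\lambda$ to $X$, and by $T:X\to X$ the quotient map. Then $T$ preserves $\mu$. For $\xi=(\omega,x,v)\in X$, let $f(\xi)=\kappa(F_\omega(x,v))$. The original map is the skew product of $T$ with $f$, and
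\[
S_n(\xi):=\sum_{k=0}^{n-1}f(T^k\xi)=\kappa\big(F_\omega^n(x,v)\big).
\]
Thus $(S_n)_{n\ge0}$ is a nearest-neighbour path in $\Z^2$ which starts at $0$. We will not need $T$ to be ergodic. Put
\[
A_n=\{\xi\in X : S_k(\xi)\ne0\text{ for }1\le k\le n\},\qquad p_n=\mu(A_n).
\]

Let $d(\xi)$ be the distance from $(x,v)$ to the endpoints of its exchanged interval. The number of trees meeting $Q_0$ has a finite second moment, so
\begin{equation}\label{eq:d}
\mu\{d\le\varepsilon\}\le C\varepsilon\qquad\text{for all }\varepsilon>0.
\end{equation}
For $m\ge1$, let $\delta_m(\xi)=\min_{0\le k<m}d(T^k\xi)$. By Lemma \ref{lem:isometry} and induction, for each $0\le k\le m$ the map $F_\omega^k$ sends the open interval of radius $\delta_m(\xi)$ about $(x,v)$ isometrically onto the interval of the same radius about $F_\omega^k(x,v)$. In particular, all points of the first interval visit the cells $S_0(\xi),\dots,S_m(\xi)$. These intervals form the tower, or beam, around the trajectory of $\xi$.

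\section{Orbit segments avoiding a small set}\label{sc:towers}

An orbit segment has a wide beam if it avoids a small neighbourhood of the discontinuities. We will need many such segments whose two ends lie in a prescribed set. They are provided by the following general fact.

\begin{lemma}\label{lem:pairs}
Let $T$ preserve a probability measure $\mu$ on $X$, let $A,B\subset X$ be measurable, and let $N\ge2$. Put
\[
P=\sum_{m=1}^{N-1}\mu\big\{\xi\in A : T^m\xi\in A,\text{ and }T^k\xi\notin B\text{ for }0\le k\le m\big\}.
\]
Then
\[
\mu(A)^2\le\Big(2\mu(B)+\frac1N\Big)\big(\mu(A)+2P\big).
\]
\end{lemma}

\begin{proof}
Given $\xi\in X$, partition $\{0,\dots,N-1\}$ into the singletons $\{k\}$ with $T^k\xi\in B$ and the maximal intervals of the remaining times. The number $g(\xi)$ of parts satisfies $\int g\,d\mu\le2N\mu(B)+1$. Let $n_i(\xi)$ be the number of times $k$ in the $i$-th part for which $T^k\xi\in A$. By the Cauchy--Schwarz inequality,
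\[
N^2\mu(A)^2=\Big(\int\sum_in_i\,d\mu\Big)^2\le\int g\,d\mu\cdot\int\sum_in_i^2\,d\mu.
\]
The sum $\sum_i(n_i^2-n_i)$ is twice the number of pairs $k<l$ in a common part with $T^k\xi,T^l\xi\in A$. For such a pair, none of $T^k\xi,\dots,T^l\xi$ lies in $B$. The invariance of $\mu$ now gives $\int\sum_in_i^2\,d\mu\le N\mu(A)+2NP$, and the lemma follows.
\end{proof}

\section{Frontier times}\label{sc:frontier}

A particle which enters a new cell close to its earlier path may have no room ahead for two new trees. We therefore ask for slightly more than a first visit.

\begin{definition}
A time $m\ge1$ is a \emph{frontier time} of $\xi\in X$ if the set $\{S_0,\dots,S_{m-1}\}$ contains neither $S_m$ nor any of its four neighbours other than $S_{m-1}$.
\end{definition}

We denote by $G_m\subset X$ the set on which $m$ is a frontier time, and we put
\[
\Phi_m=\sum_{k=1}^m\mathbf 1_{G_k},\qquad R_m=\#\{S_0,\dots,S_m\}.
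\]
For an arbitrary lattice path, $\Phi_m$ can be much smaller than $R_m$, as a square spiral shows. The trees prevent this, because they leave many holes in the set of visited cells. In the proof we use the perimeter argument familiar from bootstrap percolation (see, for example, \cite{Bo}).

\begin{lemma}\label{lem:frontier}
There are $C_1>0$ and a non-negative $\Xi\in L^1(X,\mu)$ such that, almost everywhere,
\[
R_m\le C_1\Phi_m+\Xi\qquad\text{for all }m\ge0.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_m=\{S_0,\dots,S_m\}$, and let $\per(\Gamma_m)$ be the number of edges of $\Z^2$ with exactly one endpoint in $\Gamma_m$. Adding a new cell with $j\ge1$ previously visited neighbours changes the perimeter by $4-2j$. So the perimeter increases only at frontier times, and
\begin{equation}\label{eq:perimeter}
\per(\Gamma_m)\le4+2\Phi_m.
\end{equation}

Divide every cell in the same way into equal squares of side less than $\min(a,b)/2$. Call the cell \emph{covered} if each of these squares contains a point of $\omega$ in its interior. A covered cell lies in the union of the trees, so it is never visited. Cells are covered independently, with the same positive probability. Partition $\Z^2$ into $\ell\times\ell$ blocks, and call a block \emph{bad} if it contains no covered cell. We fix $\ell$ so large that a block is bad with probability at most $64^{-2}$.

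There are at most $16^n$ connected sets of $n$ blocks which contain the block of the origin, since each of them is traced by a walk of $2(n-1)$ steps around a spanning tree. The probability that one of these sets has at least $n/2$ bad blocks is therefore at most $16^n\cdot2^n\cdot64^{-n}=2^{-n}$. Let $n_0(\omega)$ be the largest $n$ for which this happens, with $n_0=0$ if there is none. Then $n_0$ is integrable with respect to $\PP$, and hence with respect to $\mu$.

Suppose that $\Gamma_m$ meets exactly $n$ blocks. They form a connected set containing the block of the origin. If $n>n_0$, at least $n/2$ of them contain both a cell of $\Gamma_m$ and a cell outside $\Gamma_m$. Each such block contains an edge counted by $\per(\Gamma_m)$. In all cases, then, $n\le2\per(\Gamma_m)+n_0$. By \eqref{eq:perimeter},
\[
R_m\le\ell^2n\le4\ell^2\Phi_m+\ell^2(8+n_0).\qedhere
\]
\end{proof}

\section{Time reversal and concave corners}\label{sc:reversal}

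By \eqref{eq:reversal}, a reversed trajectory visits the same cells in the opposite order. This is the form that the oddness of the cocycle takes in our setting. The next lemma is the counterpart of the cancellation in \cite[Section 5]{BT}, stated for a whole beam.

\begin{lemma}\label{lem:cancel}
Let $\xi=(\omega,x,v)\in X$, $m\ge1$ and $(\bar x,\bar v)=F_\omega^m(x,v)$. Suppose that $F_\omega^j(x,v)=(\bar x',-\bar v)$ for some $j>m$, where $\bar x'$ lies on the same line of the grid as $\bar x$ and $|\bar x'-\bar x|<\delta_m(\xi)$. Then
\[
S_{j+k}(\xi)=S_{m-1-k}(\xi)\qquad\text{for }0\le k\le m-1.
\]
In particular, $S_{j+m-1}(\xi)=0$.
\end{lemma}

\begin{proof}
We have $(\bar x',\bar v)=F_\omega^m(x',v)$ for some $(x',v)$ in the interval of radius $\delta_m(\xi)$ about $(x,v)$. By the first identity in \eqref{eq:reversal},
\[
F_\omega^{j+k}(x,v)=F_\omega^k\,\I\,F_\omega^m(x',v)=\I\,F_\omega^{m-k}(x',v).
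\]
By the second one, this state points into the cell $\kappa(F_\omega^{m-k-1}(x',v))$, which is $S_{m-1-k}(\xi)$.
\end{proof}

Some trees which lie across the entrance of a new cell may have been hit already, so we are not free to remove them. Let us check that they cannot stop the particle. Let $\xi=(\omega,x,v)\in X$, and let $L$ be the line of the grid through $x$. The \emph{clear path} of $(x,v)$ is its trajectory during the time interval $[0,\frac12]$ in the table obtained by keeping only the trees which meet $L$.

Suppose, for instance, that $L$ is vertical and $v_1=1$; the other cases are symmetric. The left sides of the remaining trees lie to the left of $L$. Hence the clear path can be reflected only by horizontal sides, and it is well defined unless it hits a vertex of a tree. Its horizontal velocity remains equal to $1$, and it moves freely after time $\frac1{10}$.

Cut the intervals of $\Sigma_\omega$ at the points whose clear path hits a vertex. Let $d'(\xi)$ be the distance from $(x,v)$ to the endpoints of the resulting interval which contains it. This number depends on $\omega$ only through the trees meeting $L$. The number of these intervals pointing into $Q_0$ is at most $C(k+1)$, where $k$ is the number of trees meeting $[-1,2]^2$. Therefore
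\begin{equation}\label{eq:dprime}
\mu\{d'\le\varepsilon\}\le C\varepsilon\qquad\text{for all }\varepsilon>0.
\end{equation}
As in Lemma \ref{lem:isometry}, the clear paths starting from one interval meet the same sequence of sides. At each time in $(\frac1{10},\frac12]$ they have a common velocity, and they map the interval isometrically onto a segment parallel to $L$.

We can now define the width
\[
w_m(\xi)=\min\{\delta_m(\xi),\,d'(T^m\xi)\}<1
\]
and prove the main estimate of this section.

\begin{proposition}\label{prop:reflector}
There is $C_2>0$ such that, for every $M\ge1$,
\[
\sum_{m\ge M}\int_{A_m\cap G_m}w_m\,d\mu\le C_2\,p_M.
\]
\end{proposition}

\begin{proof}
We construct sets $E_m\subset A_m\cap G_m$ on which the particle is sent back by a corner shortly after time $m$.

\smallskip
\noindent\textbf{Step 1: the position of the corner.}
Let $\xi=(\omega,x,v)\in A_m\cap G_m$ with $w_m(\xi)>0$. Put $(\bar x,\bar v)=F_\omega^m(x,v)$, and let $L$ be the line of the grid through $\bar x$. We describe the construction when $L$ is vertical and $\bar v_1=1$. The other cases are obtained by reflecting or exchanging the coordinates.

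Let $U$ be the interior of the union of the three cells $S_m$ and $S_m\pm(0,1)$, and let
\[
Z=\{z\in\R^2 : K(z)\subset U\}.
\]
Since $m$ is a frontier time, $U$ is disjoint from the closed cells $S_0,\dots,S_{m-1}$. It is also disjoint from $L$. Put
\[
H=\bar x+(0,\tfrac45]\times[-\tfrac45,\tfrac45]\subset U.
\]
As $a,b\le\frac1{10}$, every tree which meets $H$ either meets $L$ or has its centre in $Z$.

Let $y\in\bar x+\{\frac12\}\times[-\frac12,\frac12]$ be the endpoint of the clear path of $(\bar x,\bar v)$. After reflecting the second coordinate if necessary, we may assume that its final velocity is $(1,1)$. Put $\sigma=\min(a,b)/10$. We call a pair of trees \emph{admissible} if it has the form
\[
K_1=y+[\alpha,\alpha+a]\times[\beta',\beta'+b],\qquad
K_2=y+[\alpha',\alpha'+a]\times[\beta,\beta+b],
\]
where
\begin{equation}\label{eq:admissible}
|\alpha|<\frac\sigma2,\quad 0<|\beta-\alpha|<\frac{\sigma w_m}2,\quad
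-\frac{2a}3<\alpha'<-\frac a3,\quad-\frac{2b}3<\beta'<-\frac b3.
\end{equation}
Both trees lie in $y+[-\frac18,\frac18]^2\subset H$, so their centres are in $Z$. The ordered pairs of centres allowed by \eqref{eq:admissible} form a subset of $Z\times Z$ of measure $\sigma^2ab\,w_m/9$.

Let $E_m$ be the set of those $\xi$ as above for which $\omega\cap Z$ consists of exactly two points, and these are the centres of an admissible pair.

\smallskip
\noindent\textbf{Step 2: the measure of $E_m$.}
Fix $(x,v)\in\Sigma$ with $\kappa(x,v)=0$. Fix also a lattice path $s_0=0,s_1,\dots,s_m$ which does not return to $0$ and for which $m$ is a frontier time. This path determines $L$, $U$ and $Z$. Consider the event that $x\in D(\omega)$ and $S_k=s_k$ for $k\le m$. This event, and the values of $(\bar x,\bar v)$ and $\delta_m$ on it, are determined by the trees which meet the cells $s_0,\dots,s_{m-1}$. Given $(\bar x,\bar v)$, its clear path and $d'(T^m\xi)$ are determined by the trees which meet $L$. None of these trees has its centre in $Z$.

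Hence the event, the width $w_m$ and the set of admissible pairs are functions of $\omega\setminus Z$. The process $\omega\cap Z$ is independent of $\omega\setminus Z$, and $\Leb(Z)\le3$. So, on this event, the conditional probability of $E_m$ given $\omega\setminus Z$ is at least
\[
\frac{\rho^2e^{-3\rho}}2\cdot\frac{\sigma^2ab}9\,w_m.
\]
Summing over the paths and integrating over $(x,v)$, we obtain
\begin{equation}\label{eq:Em}
\mu(E_m)\ge c\int_{A_m\cap G_m}w_m\,d\mu.
\end{equation}

\smallskip
\noindent\textbf{Step 3: the particle returns.}
Let $\xi\in E_m$ be a point whose iterates are all defined. The only trees which meet $H$ are $K_1$, $K_2$ and trees meeting $L$. So the particle follows the clear path from $\bar x$ until it comes near $y$.

Take coordinates $(y_1,y_2)$ centred at $y$. The open quadrant $\{y_1<\alpha,\ y_2<\beta\}$ is disjoint from $K_1\cup K_2$. The left side of $K_1$ contains $\{\alpha\}\times[-\frac b3,\frac b3]$, and the bottom side of $K_2$ contains $[-\frac a3,\frac a3]\times\{\beta\}$. The particle arrives inside the quadrant, along the line $y_2=y_1$. If $\alpha<\beta$, it hits $K_1$ at $(\alpha,\alpha)$ and then $K_2$ at $(2\alpha-\beta,\beta)$. If $\alpha>\beta$, it hits $K_2$ at $(\beta,\beta)$ and then $K_1$ at $(\alpha,2\beta-\alpha)$. These points do lie on the sides in question, since their coordinates are smaller than $3\sigma$ in absolute value. In both cases the particle leaves inside the quadrant, with velocity $(-1,-1)$, along the line
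\[
y_2=y_1+h,\qquad\text{where }h=2(\beta-\alpha),\quad|h|<\sigma w_m.
\]

Since $|h|<d'(T^m\xi)$, there is $\bar x'\in L$ with $|\bar x'-\bar x|=|h|$ such that the clear path of $(\bar x',\bar v)$ runs along this line after time $\frac1{10}$. As $|h|<\frac1{100}$, this clear path lies in $H$ at all positive times, and it stays to the left of $K_1\cup K_2$ up to time $\frac15$. The outgoing particle therefore follows it backwards and arrives at $\bar x'$ with velocity $-\bar v$.

We have shown that $F_\omega^j(x,v)=(\bar x',-\bar v)$ for some $j>m$, and that $S_m,\dots,S_{j-1}$ are among the three cells forming $U$. Since $|h|<\delta_m(\xi)$, Lemma \ref{lem:cancel} shows that the next cells are $S_{m-1},\dots,S_1,S_0=0$.

\smallskip
\noindent\textbf{Step 4: summation.}
Suppose that $\xi\in E_m\cap E_{m'}$ with $m<m'$. At time $m'$ the particle has not yet returned to the cell $0$, and it enters a cell for the first time. By Step 3, this must be one of the two cells other than $S_m$ which form $U$. Hence almost every point belongs to at most three of the sets $E_m$. Since $E_m\subset A_M$ for $m\ge M$, we get $\sum_{m\ge M}\mu(E_m)\le3p_M$. Together with \eqref{eq:Em}, this proves the proposition.
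\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sc:proof}

We first combine the three preceding sections into a recursive inequality for $p_n$. We then solve this inequality and pass to continuous time.

\begin{claim}\label{cl:recursion}
There is $C_3>0$ such that, for every integer $M\ge2$,
\[
p_{M^2}^2\log M\le C_3\Big(p_M+\frac1M\Big).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:recursion}]
Put $N=M^2$. For $\varepsilon\in[\frac1N,\frac1M]$, let $B_\varepsilon=\{\min(d,d')\le\varepsilon\}$. By \eqref{eq:d} and \eqref{eq:dprime}, we have $\mu(B_\varepsilon)\le C\varepsilon$. Let $P(\varepsilon)$ be the quantity in Lemma \ref{lem:pairs} for $A=A_N$ and $B=B_\varepsilon$. Since $\frac1N\le\varepsilon$, that lemma gives
\begin{equation}\label{eq:lower}
\frac{p_N^2}{\varepsilon}\le C\big(1+P(\varepsilon)\big).
\end{equation}

We now bound $P(\varepsilon)$ from above. Let $\tau(\xi)$ be the largest $m\le N-1$ such that none of $\xi,T\xi,\dots,T^m\xi$ lies in $B_\varepsilon$, with $\tau=0$ on $B_\varepsilon$. Then
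\[
P(\varepsilon)=\int_{A_N}\#\{1\le m\le\tau(\xi) : T^m\xi\in A_N\}\,d\mu(\xi).
\]
If $m<m'<N$ and $T^m\xi\in A_N$, then $S_{m'}(\xi)\ne S_m(\xi)$. So the times counted in the integrand correspond to distinct cells. By Lemma \ref{lem:frontier}, their number is at most $R_\tau\le C_1\Phi_\tau+\Xi$. Moreover, $w_m>\varepsilon$ whenever $1\le m\le\tau$, and hence
\[
\Phi_\tau\le M+\sum_{m=M}^{N-1}\mathbf 1_{G_m\cap\{w_m>\varepsilon\}}.
\]
Since $A_N\subset A_m$ for $m\le N$, it follows that
\[
P(\varepsilon)\le C+C_1Mp_M+C_1\sum_{m\ge M}\mu\big(A_m\cap G_m\cap\{w_m>\varepsilon\}\big).
\]
We integrate in $\varepsilon$ and apply Proposition \ref{prop:reflector}. This gives
\[
\int_{1/N}^{1/M}P(\varepsilon)\,d\varepsilon
\le\frac CM+C_1p_M+C_1\sum_{m\ge M}\int_{A_m\cap G_m}w_m\,d\mu
\le C\Big(p_M+\frac1M\Big).
\]
The integral of the left-hand side of \eqref{eq:lower} over the same interval equals $p_N^2\log M$, so the claim follows.
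\end{proof}

\begin{claim}\label{cl:rate}
For every $n\ge2$, we have $p_n\le C/\log n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:rate}]
Let $M_j=2^{2^j}$ and $u_j=p_{M_j}\log M_j$. By Claim \ref{cl:recursion},
\[
u_{j+1}^2=4p_{M_j^2}^2(\log M_j)^2\le4C_3(u_j+1).
\]
Let $u=\max(1,8C_3)$. We have $u_0\le u$, and $u_j\le u$ implies $u_{j+1}^2\le8C_3u\le u^2$. Thus $u_j\le u$ for all $j$. If $M_j\le n<M_{j+1}$, then $p_n\le p_{M_j}\le2u/\log n$.
\end{proof}

Let $\nu$ be the product of $\PP$, the Lebesgue measure and the counting measure on $\V$, restricted to
\[
Y=\{(\omega,x,v) : x\in Q_0\cap D(\omega),\ v\in\V\}.
\]
This finite measure is preserved by the billiard flow taken modulo $\Z^2$. Let $\mathcal R_t$ be the number of cells visited during the time interval $[0,t]$.

\begin{claim}\label{cl:range}
For every $t\ge2$, we have $\int_Y\mathcal R_t\,d\nu\le Ct/\log t$.
\end{claim}

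\begin{proof}[Proof of Claim \ref{cl:range}]
The particle crosses the lines of the grid with normal speed $1$. Hence, in flow coordinates over the section $X$, the measure $\nu$ is the product of $\PP\times\lambda$ and the Lebesgue measure in time. So, for any measurable $E\subset X$, the number of crossings during $[0,t]$ at which the state, taken modulo $\Z^2$, lies in $E$ has integral
\[
t\,(\PP\times\lambda)(E)\le8t\mu(E).
\]
Every visited cell other than the initial one is entered for a last time during $[0,t]$. Either this entrance is one of the last $n$ crossings, or the state at this entrance lies in $A_n$. Therefore
\[
\int_Y\mathcal R_t\,d\nu\le(n+1)\nu(Y)+8tp_n.
\]
It remains to take $n=\lceil\sqrt t\,\rceil$ and to use Claim \ref{cl:rate}.
\end{proof}

For every $x$, the law of $\omega-x$ conditioned on $x\in D(\omega)$ is $\mathbf P$. Hence, if $g$ is a non-negative function of the trajectory which is invariant under translations of the plane, then
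\begin{equation}\label{eq:palm}
\mathbf E\,g\le e^{\rho ab}\int_Yg\,d\nu.
\end{equation}
The area in \eqref{eq:sausage} is such a function, and it is at most $9\mathcal R_t$. So \eqref{eq:sausage} follows from Claim \ref{cl:range}.

Next, let $Y'\subset Y$ be the set of states such that at no time in $[s,t]$ is the particle at distance less than $r$ from its initial position with its initial velocity. Divide each cell into at most $4/r^2$ squares of diameter less than $r$. Along a given trajectory, consider the times in $[0,t]$ at which the state lies in $Y'$ modulo $\Z^2$, the position lies in a given small square, and the velocity has a given value. Any two of these times differ by less than $s$. Thus the total time spent in $Y'$ during $[0,t]$ is at most $16s\mathcal R_t/r^2$. By the invariance of $\nu$ and Claim \ref{cl:range},
\[
t\,\nu(Y')\le\frac{16s}{r^2}\int_Y\mathcal R_t\,d\nu\le\frac{Cst}{r^2\log t}.
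\]
In view of \eqref{eq:palm}, this proves \eqref{eq:return}.

Finally, take $r=1$ and let $t\to\infty$ in the last estimate, for each integer $s$. By Fubini's theorem and stationarity, for almost every $\omega$, almost every trajectory in $D(\omega)\times\V$ comes within distance $1$ of its starting point at arbitrarily large times. Fix such an $\omega$, let $\varphi$ be the time-one map of the flow, and let $W$ be a measurable set whose images $\varphi^n(W)$, $n\ge0$, are pairwise disjoint. For every bounded measurable set $E$ in the phase space,
\[
\int_W\sum_{n\ge0}\mathbf 1_E\circ\varphi^n\,d\Leb=\sum_{n\ge0}\Leb\big(E\cap\varphi^n(W)\big)\le\Leb(E)<\infty.
\]
Since the speed is bounded, almost every trajectory starting in $W$ tends to infinity. Hence $W$ is a null set. Thus $\varphi$ is conservative, and the flow is recurrent by the recurrence theorem of Halmos (see \cite[\S1.1]{Aa}). This completes the proof of Theorem \ref{thm:main}.\qed

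\section{Proof of Proposition \ref{prop:unbounded}}\label{sc:trapping}

In this section, a trajectory which hits a corner of the table of angle $\pi/2$ is continued by reversing its velocity. This counts as one reflection in a vertical side and one in a horizontal side. A \emph{connection} is a trajectory of positive duration which starts and ends at vertices of trees.

Almost surely, no non-trivial integer combination of the coordinates of finitely many points of $\omega$ belongs to the countable set $\frac a2\Z+\frac b2\Z$. We fix such an $\omega$.

\begin{claim}\label{cl:connections}
There are no connections and no periodic trajectories.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:connections}]
Consider a connection of duration $\theta>0$. Let $g:[0,\theta]\to\R$ be its first coordinate, and let $\epsilon_0,\epsilon_1\in\{\pm1\}$ be its initial and final horizontal velocities. The total variation of $g$ is $\theta$, so
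\[
\theta=2\sum_{\text{maxima}}g-2\sum_{\text{minima}}g-\epsilon_0g(0)+\epsilon_1g(\theta),
\]
where the sums run over the interior local extrema. A maximum lies on the left side of a tree $K(z)$ and contributes $2z_1-a$. A minimum lies on a right side and contributes $-2z_1-a$. Each endpoint contributes a term of the form $\pm z_1\pm\frac a2$. At the initial point, the sign of $\frac a2$ is positive only if $\epsilon_0$ points towards the centre of the initial tree.

Thus $\theta$ equals an integer combination of first coordinates of points of $\omega$, plus $ka/2$ for some $k\in\Z$. Here $k\le0$ unless the initial horizontal velocity points towards the centre of the initial tree. In the same way, $\theta$ equals an integer combination of second coordinates plus $lb/2$, where $l\le0$ unless the initial vertical velocity points towards that centre. By the choice of $\omega$, both combinations are trivial. Hence $k,l>0$, and the trajectory starts by entering the tree, which is impossible.

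For a periodic trajectory of period $\theta$, the same computation has no endpoint terms, and it gives $\theta\le0$.
\end{proof}

We use the following classical fact (see \cite[\S11]{St}). On a compact connected translation surface, the closure of an infinite non-periodic half-trajectory is either the whole surface, or a subsurface whose boundary is a non-empty union of saddle connections parallel to the trajectory.

Suppose that a trajectory in an unbounded component $D_0$ of $D(\omega)$ stays in $[-n+1,n-1]^2$ for all $t\ge0$, where $n$ is an integer. Let $\Pi$ be the closure of the component of $D_0\cap(-n,n)^2$ which contains it. Since $D_0$ is unbounded, $\Pi$ meets the boundary of $[-n,n]^2$. It is a polygon, possibly with holes, whose angles are $\pi/2$ and $3\pi/2$. The angles $3\pi/2$ occur at vertices of trees. Four reflected copies of $\Pi$ glue into a compact connected translation surface, whose singular points correspond to these vertices.

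By Claim \ref{cl:connections}, the lifted trajectory is not periodic. Its closure stays away from the points over the boundary of $[-n,n]^2$, so it is not the whole surface. Hence the closure contains a saddle connection parallel to the trajectory. This saddle connection also avoids the boundary of the square, so it projects to a connection in $D(\omega)$. This contradicts Claim \ref{cl:connections}.\qed

\end{document}
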